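# A minimal surface with bounded curvature and one limit end

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A properly embedded minimal surface in $\mathbb R^3$ has at most two limit ends [2]. Examples with two are plentiful: those of Riemann, of Callahan, Hoffman and Meeks [1], and of Morabito and Traizet [8]. The case of exactly one limit end is more delicate. It cannot occur in finite genus [7], and the example constructed by Traizet [10] has unbounded curvature. To our knowledge, it has remained open whether one limit end is compatible with bounded curvature. We prove that it is.

**Theorem 1.** *There exists a connected, properly embedded minimal surface $\mathcal M\subset\mathbb R^3$ with bounded Gaussian curvature and exactly one limit end. It has infinite genus and two orthogonal vertical planes of symmetry. Its bottom end is catenoidal, and its top end is the limit end. All other ends are horizontal planar ends, and the distances between consecutive ones lie between two positive constants.*

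Recall how Mazet, Rodríguez and Traizet [5] obtained a surface with bounded curvature and one limit end in $\mathbb R^2\times\mathbb S^1$. They start from Karcher's saddle towers, whose fundamental piece is described by a polygon with alternately marked edges, and let the number of ends tend to infinity. They arrange that the conjugate function, which is the distance to a plane of symmetry, keeps its sign. This sign rules out degeneration and controls the normal near the symmetry curves.

We carry the passage to infinitely many ends over to $\mathbb R^3$. The saddle towers are replaced by surfaces with two catenoidal ends, $m$ planar ends and two vertical planes of symmetry. Surfaces of this type were found by Costa for $m=1$, by Wohlgemuth [12] for $m=2$, and by Weber and Wolf [11] for odd $m$. The expectation that they have a limit with one limit end is not ours; see [6]. However, [11] proves neither embeddedness nor estimates independent of $m$. A quarter of such a surface is a strip with alternately marked edges, and the distances to the two planes of symmetry are positive harmonic functions on it. We derive both embeddedness and the estimates from this positivity.

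Section 2 describes these finite towers. In Section 3 we show that their horizontal level curves are monotone, and in Section 4 we prove estimates independent of $m$. In Section 5 we pass to the limit and bound the curvature. Section 6 concerns the behavior at the limit end. The appendix constructs the finite towers, so no result of [11, 12] is needed.

## 2. Preliminaries

Let $S=\{z=t+is:\ 0<s<\pi\}$ and $w=e^z$. We call $t$ the *level* of $z$, the line $s=0$ the *outer side*, and the line $s=\pi$ the *inner side*. For a function $u$ we write $\bar u(t)=u(t+i\pi/2)$. The letters $c,C$ denote positive constants; outside the appendix they are absolute.

A positive harmonic function $u$ on $S$ satisfies Harnack's inequality $|\nabla\log u|\le1/\sin s$. Suppose that $u$ vanishes on a boundary interval containing $\zeta$, and that $z$ lies at the same level as $\zeta$, at distance $d$ from it. Integrating Harnack's inequality gives
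$$u(z)\le2\tan(d/2)\,|\nabla u(\zeta)|.\tag{1}$$

**Definition 1.** A *configuration* consists of real numbers $b_1<\dots<b_m$ and $a_1<\dots<a_n$, with $n\equiv m \pmod 2$. Its *vertices* are the outer vertices $b_j$, the inner vertices $a_j+i\pi$, and the two ends $\pm\infty$ of $S$. They divide $\partial S$ into *edges*, which are marked alternately $X$ and $Y$.

At the vertices $b_j$, $a_j+i\pi$, $-\infty$, $+\infty$ we use the coordinates $\xi=z-b_j$, $a_j+i\pi-z$, $e^z$, $-e^{-z}$ respectively, and we put $\varrho=|\xi|$. A radius $r$ is *free* at a vertex if the half-disk $\{\varrho<r,\ \operatorname{Im}\xi>0\}$ lies in $S$ and its diameter contains no other vertex.

An *$X$-function* is a harmonic function on $S$ which vanishes on the $X$-edges, has zero normal derivative on the $Y$-edges, and is $O(\varrho^{-1/2})$ at the vertices. At a vertex $q$ it has an expansion
$$u=\sum_{k=-1,1,3,\dots}u_k(q)\,\varrho^{k/2}\cos(k\vartheta/2),$$
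where the angle $\vartheta\in[0,\pi]$ is measured from the $Y$-edge. If $u_{-1}(q)=0$ and $r$ is less than a free radius, then
$$u_1(q)=\frac2{\pi\sqrt r}\int_{\varrho=r}u\cos(\vartheta/2)\,d\vartheta.\tag{2}$$
Exchanging the marks defines *$Y$-functions* and their coefficients. We use the maximum principle for these mixed conditions freely. It follows by reflection, and it tolerates finitely many exceptional boundary points near which the function is bounded on the relevant side.

Four copies of $S$, glued along the edges, form a hyperelliptic Riemann surface on which $\sqrt\xi$ is a local coordinate. The $X$-functions are the harmonic functions on it with at most simple poles at the vertices and with the appropriate parities. Hence for each vertex $q$ there is a unique $X$-function $K^X_q$ whose coefficient $u_{-1}$ is $1$ at $q$ and $0$ at the other vertices. It is positive and depends smoothly on the configuration. Put
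$$M^X_{qq'}=(K^X_q)_1(q'),$$
define $K_q^Y$ and $M^Y$ likewise, and let $M=M^X+M^Y$. By Green's formula these matrices are symmetric.

Green's formula also applies when $u$ satisfies the boundary conditions of an $X$-function but is only the product of a harmonic function and a smooth cutoff $\chi(t)$. If $\chi=1$ near $q$ and near the poles of $u$, it gives
$$u_1(q)=\sum_{q'}M^X_{qq'}u_{-1}(q')-\frac2\pi\int_SK^X_q\,\Delta u.\tag{3}$$

**Lemma 1.** *Let $r,r'$ be free radii at vertices $q\ne q'$. Let $d$ be the distance, in the metric $|dz|/\sin s$, between the points $\xi=ir/2$ near $q$ and $\xi=ir'/2$ near $q'$. Then $M^X_{qq'}$ and $M^Y_{qq'}$ are at least $c\,(rr')^{-1/2}e^{-d}$.*

*Proof.* By the maximum principle, $K^X_q\ge(\varrho^{-1/2}-\varrho^{1/2}/r)\cos(\vartheta/2)$ for $\varrho<r$. So $K^X_q\ge r^{-1/2}/2$ at the first point. Apply Harnack's inequality, and then (2) at $q'$ with radius $r'/2$. ∎

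**Lemma 2.** *Let $R(w)$ be a real rational function with only real zeros, whose poles are simple and located at vertices. Assume $R\ge0$ on the $Y$-edges and $R\le0$ on the $X$-edges. Put $\varphi=\sqrt R$ and $\hat p_q=\lim_{z\to q}\varrho^{1/2}|\varphi|$. Then, for each pole $q$,*
$$(M\hat p)_q=\sum_{q'}G_{qq'}\hat p_{q'},\qquad G_{qq'}\ge0,\tag{4}$$
*where the sum is over the poles. If two poles $q,q'$ bound an edge, then $G_{qq'}\ge2\min(M^X_{qq'},M^Y_{qq'})$. If $\varphi(S)$ lies in a quadrant, then $G=0$.*

*Suppose instead that the sign conditions hold only on the support of a cutoff $\chi(t)$, which equals $1$ near the poles and is constant near $\pm\infty$. Then (4) holds with an error of at most $\frac2\pi\int_S(K^X_q+K^Y_q)|\Delta(\chi\varphi)|$.*

*Proof.* The functions $u=\operatorname{Re}\varphi$ and $v=\operatorname{Im}\varphi$ satisfy the $X$ and $Y$ boundary conditions respectively. At a pole write $u_{-1}=\varepsilon_q\hat p_q$ and $v_{-1}=\varepsilon'_q\hat p_q$, with signs $\varepsilon_q,\varepsilon_q'$.

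If the $Y$-edge lies on the side $\xi>0$, then $\varphi$ has a real expansion in odd powers of $\sqrt\xi$, so $\varepsilon'_q=-\varepsilon_q$ and $v_1=u_1$. Otherwise the expansion is purely imaginary, so $\varepsilon'_q=\varepsilon_q$ and $v_1=-u_1$. In both cases $\varepsilon_qu_1+\varepsilon'_qv_1=0$. Inserting (3) gives (4), with the stated error, where
$$G_{qq'}=(1-\varepsilon_q\varepsilon_{q'})M^X_{qq'}+(1-\varepsilon'_q\varepsilon'_{q'})M^Y_{qq'}.$$
The product $\varepsilon_q\varepsilon'_q$ has opposite signs at the two ends of an edge. So for such a pair exactly one of the two brackets equals $2$. ∎

**Definition 2.** A *tower* is a configuration with $n=m\ge2$, together with functions $x=\sum p_qK^X_q$ and $y=\sum p_qK^Y_q$, such that:

1. $p_q>0$ at the outer vertices and at $\pm\infty$, and $p_q=0$ at the inner vertices;
2. $(Mp)_{b_j}=0$ for all $j$;
3. $4(x_z^2+y_z^2)=-1$, that is, $(x,y,t)$ is a conformal minimal immersion.

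**Proposition 1.** *There is a tower for every $m\ge2$.*

This is proved in the appendix.

Given a tower, condition 3 provides a holomorphic function $H=h+i\theta$ on $S$ with $2ix_z=\cosh H$ and $2y_z=\sinh H$. Thus
$$x_s=\cosh h\cos\theta,\qquad x_t=\sinh h\sin\theta,\qquad y_s=-\cosh h\sin\theta.\tag{5}$$
Near a vertex, $e^{H}$ and $e^{-H}$ are meromorphic in $\sqrt\xi$. Moreover $|\cosh H|$ is comparable to $\varrho^{-3/2}$ at the outer vertices and to $\varrho^{-1/2}$ at the others; at the inner vertices we use that $x_1>0$, by (2). Hence, up to a holomorphic function of $\xi$,
$$H=\pm\tfrac32\log\xi\ \text{ at the outer vertices},\qquad H=\pm\tfrac12\log\xi\ \text{ at the others}.\tag{6}$$

Since $x,y>0$, Hopf's lemma and (5) determine $\theta$ modulo $2\pi$ on each edge, and (6) determines its jumps. So, for a suitable branch, $\theta$ is the bounded harmonic function with these boundary values:

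| | $X$-edge | $Y$-edge |
|---|---|---|
| outer side | $0$ | $3\pi/2$ |
| inner side | $\pi$ | $\pi/2$ |

Two operations preserve the class of towers. Exchanging $x,y$ and the marks replaces $H$ by $3\pi i/2-H$. The reflection $t\mapsto-t$ changes the sign of $h$ and preserves $\theta$.

**Lemma 3.** *Every tower has the following properties.*

1. *$|H'(z)|\le C/\min(1,d)$, where $d$ is the distance from $z$ to the finite vertices.*
2. *At a finite vertex, $h\to+\infty$ if the mark changes from $X$ to $Y$ as $t$ increases, and $h\to-\infty$ otherwise. In particular, every finite edge contains a zero of $h$.*
3. *If $h$ vanishes at a boundary point of level $t$, then $|\bar h(t)|\le2$.*
4. *At the level $t$ of a finite vertex, $\bar x(t)+\bar y(t)\le Ce^{|\bar h(t)|}$.*
5. *If $t'\le t$ lie in the closure of an outer $X$-edge, then $\bar h(t)-\bar h(t')\ge\frac12(t-t')-C$.*

*Proof.* Item 1 holds by reflection, because $\theta$ is bounded and constant on each edge. Item 2 follows from (6) and the table.

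On an $X$-edge we have $|\nabla x|=\cosh h$, so (1) gives $\bar x\le2\cosh h$ at the same level. At the level of a zero of $h$ it follows that $|\sinh\bar h|\le|\nabla x|\le\bar x\le2$. The same holds for $y$ on a $Y$-edge. This proves item 3.

For item 4, consider the $X$-edge at the vertex. If it is shorter than $1$, apply the bound $\bar x\le2\cosh h$ at a zero of $h$. Otherwise apply it at distance $1/2$ from the vertex, and use item 1. Harnack's inequality concludes, and $y$ is treated likewise.

Finally, on the line $s=\pi/2$ the $s$-derivatives of the Poisson kernels of the inner and outer sides are $+(2\pi\cosh^2u)^{-1}$ and $-(2\pi\cosh^2u)^{-1}$, where $u$ is the difference of levels. The table then gives $\bar h'=\theta_s\ge\frac12-Ce^{-\operatorname{dist}(t,\partial J)}$ over an outer $X$-edge $J$. This proves item 5. ∎

## 3. The level curves

**Proposition 2.** *In a tower, $\theta\le\pi$ at every level in the closure of an outer $X$-edge, and $\theta\ge\pi/2$ at every level in the closure of an outer $Y$-edge.*

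By (5), $y_s\le0$ in the first case and $x_s\le0$ in the second. At the level of an outer vertex both inequalities hold.

*Proof.* It suffices to show that $\theta<\pi$ over an open outer $X$-edge $J$. We first establish an inequality at any point $P=t+is$ with $t\in J$ and $\theta(P)\le\pi$.

By the table, $F=\exp\big(\frac23(H+z/2)\big)$ maps $S$ into the upper half-plane. On $J$ the function $\theta$ is minimal, so $h_t=\theta_s>0$ there. Hence $F$ maps $J$ increasingly onto $(0,\infty)$. Let $t'\in J$ satisfy $F(t')=|F(P)|$, and put $D=|t-t'|$. Then $|h(t')-h(P)|=D/2$, so
$$x_s(t')=\cosh h(t')\le e^{D/2}\cosh h(P).\tag{7}$$

Let $\delta$ be the angle at $P$ between the hyperbolic geodesics to $t$ and to $t'$. Then $\delta/2\pi$ is the harmonic measure at $P$ of the interval between $t$ and $t'$. With $\tau=\tan(s/2)$ and $\sigma=\tan(\delta/2)$, the Poisson formula gives $\tanh(D/2)=\tau\sigma=:\kappa$.

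The function $F$ maps this interval into $(0,|F(P)|)$ or into $(|F(P)|,\infty)$. Seen from $F(P)$, each of these has harmonic measure $(\pi-\arg F(P))/2\pi$. The maximum principle, as in Löwner's lemma, gives
$$\delta\le\pi-\tfrac13\big(2\theta(P)+s\big).\tag{8}$$

We now use that $x>0$. Let $u$ be a positive harmonic function in the upper half-plane which vanishes on an interval around $0$, and let $\partial$ be the vertical derivative. The Poisson representation and the inequality $8\lambda^2(1-\lambda^2)\le(1+\lambda^2)^2$ give $-\partial u(i)\le\frac18\partial u(0)$.

Transplant this by the conformal map of $S$ sending $t'$ to $0$ and $P$ to $i$. Its derivative has modulus $1/\sin s$ at $P$ and $\sin s/(2\cosh D-2\cos s)$ at $t'$. If $e$ is the unit vector at $P$ pointing along the geodesic to $t'$, we obtain
$$\partial_ex(P)\le\frac{\cosh D-\cos s}{4\sin^2s}\,x_s(t')=\frac{(1+\tau^2)(1+\sigma^2)}{8(1-\kappa^2)}\,x_s(t').$$
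On the other hand, (5) gives $\partial_ex(P)\ge\cosh h(P)\cos(\pi-\theta(P)+\delta)$. Together with (7), this yields
$$\cos(\pi-\theta(P)+\delta)\le\frac{(1+\tau^2)(1+\sigma^2)}{8(1-\kappa^2)}\sqrt{\frac{1+\kappa}{1-\kappa}}.\tag{9}$$

Suppose now that $\theta\ge\pi$ somewhere on a level $t\in J$. Since $\theta(t)=0$, one of two cases occurs.

*Case 1: $\theta(P)=\pi$ at a point $P$ of this level with $s\le\pi/2$.* By (8), $\delta\le(\pi-s)/3$, so the left side of (9) is at least $1/2$. We have $\tau\le1$ and $\sigma^2\le1/3$. Also $\kappa\le1/3$, because $3\tan\frac{\pi-s}6\le\tan\frac{\pi-s}2=1/\tau$. Therefore $(1+\tau^2)(1+\sigma^2)=1+\tau^2+\sigma^2+\kappa^2\le22/9$. The right side of (9) is then at most $11\sqrt2/32<1/2$, a contradiction.

*Case 2: $\bar\theta(t)<\pi$, and $\theta(t+is_1)\ge\pi$ for some $s_1\in(\pi/2,\pi)$.* By the table, the harmonic function $E=3\pi/2-s/2-\theta$ is positive. Harnack's inequality gives
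$$\bar E(t)\le\tan(s_1/2)\,\frac{\pi-s_1}2\le1.$$
So $\theta(P)\ge5\pi/4-1$ at $P=t+i\pi/2$, and (8) gives $\delta\le2/3$. Then $\pi-\theta(P)+\delta<\pi/3$, so the left side of (9) exceeds $1/2$. Since $\tau=1$ and $\sigma=\kappa\le\tan\frac13<0.35$, the right side is less than $0.47$. This is again a contradiction. ∎

## 4. Estimates independent of the number of ends

**Proposition 3.** *There are constants $\ell\in(0,1]$ and $C$ such that every tower satisfies:*

- *(a) every finite edge has length at least $\ell$;*
- *(b) $|\bar h|\le C$ on $[b_1,b_m]$, $\ b_{j+1}-b_j\le C$ for all $j<m$, and $b_1-C\le a_1<a_m\le b_m+C$;*
- *(c) $\big|\#\{i:a_i\le b_j\}-j\big|\le C$ for all $j$.*

We prove (a) for outer edges, then (b), then (c), and finally (a) for inner edges. In arguments by contradiction we consider sequences of towers, with $m$ allowed to vary, and pass to subsequences without comment.

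**Lemma 4.** *The lengths of the finite outer edges are bounded below.*

*Proof.* Suppose that an outer $X$-edge with left endpoint $0$ has length $\epsilon\to0$. It contains a zero $t'$ of $h$, and (1) gives $x(t'+i\epsilon)\le C\epsilon$. By Harnack's inequality, $x(i\epsilon)\le C\epsilon$.

On the level $0$ we have $x_s\le0$, by Proposition 2. So $\bar x(0)\le C\epsilon$, and $\cosh H\to0$ locally uniformly in $S$. Since $\theta\le\pi$ on the level $0$, it follows that $H\to i\pi/2$.

If the $Y$-edge ending at $0$ had length bounded below, then $\theta$ would exceed $\pi$ at a fixed point close to it. So its length also tends to $0$. The same argument for $y$ now gives $\sinh H\to0$, which is absurd. ∎

The next lemma is the balancing condition for a catenoidal neck between two nearly flat sheets, in the spirit of [9].

**Lemma 5.** *Consider a sequence of towers, each with an outer $X$-edge over the levels $(b',b)$ and an inner $X$-edge over the levels $(a',a)$. Infinite endpoints are allowed. Let $(t_-,t_+)$ be the intersection of these intervals, and put*
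$$v_+=\frac{e^{-b}}{e^{-a}+e^{-b}},\qquad v_-=\frac{e^{b'}}{e^{a'}+e^{b'}}.$$
*If $t_+-t_-\to\infty$ and $\bar h(t_+)\to+\infty$, then $\bar h(t_-)\to-\infty$ and $v_++v_-\to1/2$.*

*Proof.* The levels $t_\pm$ are finite, since the two edges meeting at $\pm\infty$ have different marks. Between these levels $H-z$ is real on both sides of $S$ and has bounded imaginary part. By reflection, for $k>0$,
$$H-z=\sum_{j\in\mathbb Z}f_jw^j,\qquad f_j\in\mathbb R,\qquad|f_k|\le Ce^{-kt_+},\quad|f_{-k}|\le Ce^{kt_-}.$$
Translate so that $f_0=0$. Then $\bar h(t)=t+O(1)$ on $[t_-,t_+]$, so $t_+\to\infty$.

Let $\rho=(e^{-a}+e^{-b})^{-1}$, which is comparable to $e^{t_+}$. Put $W=w/\rho$ and assume $v_+\to v$. At bounded distance from the level $t_+$ we have $\bar h\to\infty$. So by items 2 and 3 of Lemma 3, no vertices other than $b$ and $a+i\pi$ stay at bounded distance from that level. The boundary values of $\theta$ and the normalization $f_0=0$ then give
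$$e^H/\rho\to W\,(1-vW)^{-3/2}\,\big(1+(1-v)W\big)^{-1/2},$$
locally uniformly up to the boundary, away from the vertices. Comparing the coefficients of $W$ in $H-z$, we find
$$\rho f_1\to2v-\tfrac12.\tag{10}$$
Integrating $2y_z=\sinh H$, and using that $y=0$ on the $Y$-edges, we find
$$\frac y\rho\to\operatorname{Re}\sqrt{\frac{1+(1-v)W}{1-vW}}.$$

This limit equals $1$ at $W=0$. Put $t_0=\max(t_-,0)$, so that $e^{t_0}=o(\rho)$. Since $|\bar y'(t)|\le Ce^t$ on $[t_0,t_+]$, we conclude that $\bar y(t_0)/\rho\to1$.

If $t_-$ were bounded below, item 4 of Lemma 3 and Harnack's inequality would give $\bar y(t_0)=O(e^{t_0})=o(\rho)$. Hence $t_-\to-\infty$. So $\bar h(t_-)\to-\infty$ and $\bar y(0)/\rho\to1$.

We may now reflect and repeat the argument at $t_-$. With $\rho'=(e^{a'}+e^{b'})^{-1}$, we get $\bar y(0)/\rho'\to1$ and $-\rho'f_{-1}=2v_--\frac12+o(1)$. In particular $\rho'/\rho\to1$.

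On the level $0$ we therefore have $h=O(\rho^{-1})$ and $\theta=s+(f_1-f_{-1})\sin s+O(\rho^{-2})$. Since $x$ vanishes at both ends of this level,
$$0=\int_0^\pi\cosh h\cos\theta\,ds=-\frac\pi2(f_1-f_{-1})+O(\rho^{-2}).$$
Multiplying by $\rho$ and using (10) gives $v_++v_-\to1/2$. ∎

*Proof of (b).* By item 5 of Lemma 3 and its counterpart for $Y$-edges, the first two assertions follow once $|\bar h(b_j)|$ is bounded. Call a sequence of outer vertices $b$ *flat* if $|\bar h(b)|\to\infty$. We must show that there is no such sequence.

Let $b$ be flat. After exchanging $x$ and $y$ if necessary, $\bar h(b)\to+\infty$. At bounded distance from the level $b$, the function $h$ has no boundary zeros. So there is no other outer vertex there, and at most one inner vertex. By item 1 of Lemma 3, $h$ is positive on the boundary at these levels. By item 2, the mark changes from $X$ to $Y$ at $b$, and also at the inner vertex if there is one.

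The composition of our two operations preserves the sign of $h$. Applying it if necessary, we may assume that the inner edge just below the level $b$ is an $X$-edge, ending at a level $a\ge b$. Lemma 5 then applies with $t_+=b$ and $v_+\ge1/2$. It follows that $v_+\to1/2$, that is, $a-b\to0$. We have shown:

$(*)$ *For every flat sequence $b$ there are inner vertices at levels $b+o(1)$.*

Knowing that $a-b\to0$, we can apply Lemma 5 on either side of $b$. Since $m\ge2$, one of the two outer edges at $b$ is finite, and by symmetry we may take it to be the $X$-edge $(b',b)$. Lemma 5 gives $v_-\to0$ and $\bar h(t_-)\to-\infty$. Thus $a'-b'\to+\infty$ and $t_-=a'$.

By item 5 of Lemma 3, $\bar h\to-\infty$ uniformly on $[b',a']$. In particular $b'$ is flat, so $(*)$ provides an inner vertex at a level $a''=b'+o(1)$. Between the levels $a''$ and $a'$ there is then a finite inner edge, and hence a boundary zero of $h$. This contradicts item 3 of Lemma 3.

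It remains to bound $a_1$ from below; the bound for $a_m$ follows by reflection. Assume that $(-\infty,b_1)$ is an $X$-edge. Item 5 gives $\bar h(t)\le C-(b_1-t)/2$ for $t\le b_1$. The inner edge over $(a_1,a_2)$ is an $X$-edge and contains a zero of $h$, so $a_2\ge b_1-C$. If $b_1-a_1\to\infty$, then $\bar h(a_1)\to-\infty$. Lemma 5, after reflection, gives $\bar h(\min(a_2,b_1))\to+\infty$, which is impossible. ∎

*Proof of (c).* Let $\ell\le1$ be a lower bound from Lemma 4. Fix $2\le J\le m-1$ and consider the band
$$Z=\{b_J+\ell/4<t<b_J+3\ell/4\}\cap S.$$

We first record two consequences of (b). By (6), the lower bound on outer edges and the bound on $\bar h$, we have $p_{b_j}\ge c$ for all $j$.

Also $x,y\le C$ on $Z$. Indeed, $\bar x,\bar y\le C$ on $[b_1,b_m]$, by item 4 of Lemma 3. On $Z\cap\{s\le\pi/2\}$ the gradients of $x$ and $y$ are bounded. On $[b_J,b_{J+1}]\times[\pi/2,\pi]$ we use the maximum principle, since $x$ and $y$ are nonincreasing in $s$ on the levels $b_J$ and $b_{J+1}$.

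Let $\nu$ be the number of inner vertices below the level $b_J+3\ell/4$, and put $k=J-\nu$. We claim that $k\le C$, and we may assume $k\ge0$. Take
$$R(w)=\pm\,w\,\frac{\prod_{i\le\nu}(w+e^{a_i})}{\prod_{j\le J}(w-e^{b_j})}.$$
For one choice of sign, this satisfies the sign conditions of Lemma 2 below the level $b_J+3\ell/4$. Let $\chi(t)$ decrease from $1$ to $0$ in the middle half of $Z$, and put $\eta=\sup_Z|\varphi|$. The real and imaginary parts of $\varphi$ satisfy homogeneous boundary conditions on $Z$. So Caccioppoli's inequality gives $\|\Delta(\chi\varphi)\|_{L^2}\le C\eta$.

Multiply (4) by $p_q$ and sum over $q=b_1,\dots,b_J$. The off-diagonal entries of $M$ are positive, so the left side is at most
$$\sum_{j\le J}\hat p_{b_j}(Mp)_{b_j}=0.$$
The total error is at most $\frac2\pi\int(x+y)|\Delta(\chi\varphi)|\le C\eta$. On the right side we keep only the term $q=b_{J-1}$, $q'=b_J$, which is at least $c\,\hat p_{b_J}$ by Lemma 1. Therefore
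$$\hat p_{b_J}\le C\eta.\tag{11}$$

On the other hand, for $t>b_J$ we have $|\varphi(t+is)|\le|\varphi(t)|$ and
$$\frac d{dt}\log\Big(|\varphi(t)|^2(e^t-e^{b_J})\Big)\le1+\nu-(J-1)=2-k.$$
Hence $\eta\le C\hat p_{b_J}e^{-k\ell/8}$. Comparing with (11) gives $k\le C$.

Thus at least $J-C$ inner vertices lie below the level $b_{J+1}$. By reflection, at least $m-J-C$ lie above the level $b_J$. These statements are trivial for the remaining values of $J$. Since there are exactly $m$ inner vertices, (c) follows. ∎

*Proof of (a) for inner edges.* Suppose that an inner edge shrinks to a point, which we translate to $\zeta=i\pi$. By Lemma 4 and (c), the number of vertices in any bounded range of levels is bounded. So we may assume that the vertices converge. By (b) and item 4 of Lemma 3, the functions $H,x,y$ converge too, up to the boundary away from the limits of the vertices. The limit of $\theta$ is not constant, so the limits of $x$ and $y$ are nonconstant, and hence positive.

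Look at the marks on the two sides of $\zeta$ in the limit. If they agree, one of the edges shrinking to $\zeta$ has the other mark. So in every case, after exchanging the marks if necessary, an $X$-edge shrinks to $\zeta$ and at least one side of $\zeta$ is marked $Y$.

The shrinking $X$-edge contains a zero of $h$. By (1), the limit of $x$ satisfies $x(\zeta-id)\le2\tan(d/2)$. But this limit is positive and satisfies the Neumann condition on at least one side of $\zeta$. The maximum principle then gives $x(\zeta-id)\ge c'\sqrt d$ for some $c'>0$ and all small $d$. This contradiction completes the proof of Proposition 3. ∎

## 5. The limit surface and its curvature

For each $m\ge2$ choose a tower, normalized so that $b_1=0$ and $(-\infty,0)$ is an $X$-edge. By Proposition 3, along a subsequence every $a_j$ and every $b_j$ converges as $m\to\infty$. We keep the same letters for the limits. They satisfy
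$$\ell\le b_{j+1}-b_j\le C,\qquad a_{j+1}-a_j\ge\ell,\qquad a_1\ge-C.$$

Along a further subsequence, $H$, $x$ and $y$ converge smoothly up to the boundary away from the vertices, and their expansions at the vertices converge. The limit satisfies (5), (6), the table and Proposition 2. The functions $x,y$ are positive in $S$. By Hopf's lemma, $x$ is also positive on the $Y$-edges and $y$ on the $X$-edges. Moreover $|\bar h|\le C$ on $[a_1,\infty)\cup[0,\infty)$.

Take four copies of $\overline S\setminus\{b_1,b_2,\dots\}$ and map them to $\mathbb R^3$ by $(\pm x,\pm y,t)$. Glue copies differing in the first sign along the $X$-edges, and copies differing in the second sign along the $Y$-edges. By Schwarz reflection we obtain a conformal minimal immersion of a connected surface $\Sigma$. At an inner vertex the metric is regular in the coordinate $\sqrt\xi$, by (6). Let $\mathcal M$ be the image.

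The immersion is proper, because $t$ is one of its coordinates and $x^2+y^2\to\infty$ at each $b_j$.

It is also injective. On each level, Proposition 2 shows that $x$ or $y$ is nonincreasing in $s$. That function is analytic in $s$, and (5) shows that it is nonconstant. Indeed, as $s\to0$ the angle $\theta$ tends to $3\pi/4$ on the level of an outer vertex; on other levels it tends to $0$ or $3\pi/2$ without attaining that value. So the function is strictly decreasing, and $(x,y,t)$ is injective on one copy. Finally, $x$ vanishes only on the closed $X$-edges and $y$ only on the closed $Y$-edges, so different copies meet only where they are glued. Hence $\mathcal M$ is properly embedded.

Near $b_j$ and near $-\infty$, the point $(x,y)$ equals $p\varrho^{-1/2}(\cos\frac\vartheta2,\sin\frac\vartheta2)+O(\varrho^{1/2})$ with $p>0$. At $b_j$ the height $t$ tends to $b_j$, so we have a horizontal planar end. At $-\infty$ we have $t=\log\varrho$, so we have a catenoidal end.

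The part of $\Sigma$ above any level is connected. Consequently $\Sigma$ has exactly one further end, and it is the limit of the planar ends. With its punctures filled in, the part below a generic level is a double cover of a disk, branched at the vertices below that level. So $\Sigma$ has infinite genus.

The following proposition completes the proof of Theorem 1.

**Proposition 4.** *The Gaussian curvature of $\mathcal M$ is bounded.*

*Proof.* By (5) the induced metric is $\cosh^2h\,|dz|^2$, whose curvature is $-|H'|^2/\cosh^4h$. At distance at least $\ell/2$ from the finite vertices, $|H'|\le C$ by Lemma 3.

Within distance $\ell/2$ of a finite vertex, subtract from $H$ the logarithmic term in (6). The difference has bounded imaginary part and extends by reflection to the disk of radius $\ell$. It is bounded at $\xi=i\ell/2$, because $\bar h$ is bounded. So it is bounded on the disk of radius $\ell/2$, uniformly over all finite vertices. There we obtain $\cosh h\ge c\varrho^{-1/2}$ and $|H'|\le C/\varrho$, and hence $|H'|^2/\cosh^4h\le C$. ∎

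## 6. Asymptotic behavior

**Proposition 5.** *Every sequence of translates $\mathcal M-(0,0,b_j)$, with $j\to\infty$, has a subsequence converging smoothly on compact sets to a properly embedded minimal surface. The limit has bounded curvature and two limit ends, and all its other ends are planar.*

*Proof.* The estimates of Proposition 3 pass to $\mathcal M$ and are invariant under translation. So the argument of Section 5 applies to the translated configurations. Their limit has outer and inner vertices tending to both $+\infty$ and $-\infty$. ∎

**Remark.** It is natural to expect that these limits are the periodic surface of Callahan, Hoffman and Meeks [1] with two vertical planes of symmetry. We do not prove this.

## 7. Appendix

For completeness, we prove Proposition 1. We optimize a renormalized Dirichlet energy over conformal structures, a principle going back to Douglas. It has recently been combined with reflection symmetries in eigenvalue problems [3, 4]. Here $m\ge2$ is fixed, and constants may depend on $m$ and on the sequence under consideration.

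We need a continuity property of the kernels. Suppose that the vertices of a sequence of configurations converge, where inner vertices may collide and even numbers of vertices may escape to $\pm\infty$. The limit configuration has a vertex wherever the limiting mark changes. If a vertex $q$ collides with no other, then $K^X_q$ and $K^Y_q$ converge to the kernels of the limit.

To see this, keep the Dirichlet condition only on a short arc of fixed size issuing from $q$. The corresponding kernel dominates ours and is bounded away from $q$. So subsequential limits exist, and the maximum principle identifies them. In particular, the entries of $M$ between vertices that do not collide converge.

For a configuration, define
$$\Lambda=\sup\{\,p\cdot Mp\ :\ p_{\pm\infty}=1,\ \ p_q=0\text{ at the inner vertices}\,\},$$
and let $N$ be the block of $M$ indexed by the outer vertices. The off-diagonal entries of $M$ are positive, so by the Perron–Frobenius theorem $\Lambda$ is finite exactly when $N$ is negative definite.

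In that case the maximizer $p$ is unique and satisfies $(Mp)_{b_j}=0$. It is nonnegative, since replacing each $p_q$ by $|p_q|$ does not decrease $p\cdot Mp$. The equation $(Mp)_{b_j}=0$ then forces $p_{b_j}>0$.

We minimize $\Lambda$ over the configurations with $n=m$ whose vertices are symmetric under $t\mapsto-t$.

**Step 1: $\Lambda$ is finite for some configuration.** Take $a_j=b_j=(j-\frac{m+1}2)L$ and let $L\to\infty$. Seen from the level $b_j$, the configurations converge to the one with $m=n=1$ and $a_1=b_1=0$. For this limit apply Lemma 2 to $R=\pm w/(1-w^2)$, whose square root takes values in a quadrant. Equation (4) shows that the diagonal entry of $M$ at the outer vertex is negative.

The limit kernels tend to $0$ at $\pm\infty$. So by the maximum principle and (2), the off-diagonal entries of $N$ tend to $0$. Hence $N$ is negative definite for large $L$.

**Step 2: the minimum is attained.** Consider a sequence of symmetric configurations along which $\Lambda$ is bounded above. Put $T=\max(a_m,b_m)\ge0$, and apply Lemma 2 to
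$$R(w)=\pm\frac{(w+1)^2\prod_j(w+e^{a_j})}{w\prod_j(w-e^{b_j})}.$$
By symmetry $\hat p_{\pm\infty}=1$. A direct computation gives
$$\hat p_{b_j}^2\ge(e^{b_j}+e^{a_m})\,e^{-(m-1)(b_m-b_j)}\ge e^{T-m(b_m-b_j)}.$$
By (4), $\Lambda\ge G_{qq'}\hat p_q\hat p_{q'}$ for each outer edge with endpoints $q,q'$.

Suppose that $b_m-b_{m-1}\to\infty$. Use the edge $(b_m,+\infty)$, with free radii $1$ and $e^{-T}$. Lemma 1 gives
$$\Lambda\ge c\,e^{T/2}e^{b_m-T}e^{T/2}=c\,e^{b_m}.$$
This is impossible, since $2b_m\ge b_m-b_{m-1}$.

So at least two outer vertices stay at bounded distance from $b_m$. Let $\epsilon$ be the length of the shortest edge between such vertices. Lemma 1, with both radii equal to $\min(\epsilon,1)$, gives $\Lambda\ge ce^T/\min(\epsilon,1)$. Hence $T$ is bounded, so all finite vertices stay bounded, and the outer ones do not collide.

If inner vertices collide, the limit has $n'\le m-2$ inner vertices, at levels $a_i'$. For this limit apply Lemma 2 to
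$$R(w)=\pm\,w\,(w+1)^{m-n'-2}\,\frac{\prod_i(w+e^{a'_i})}{\prod_j(w-e^{b_j})},$$
whose only poles are the outer vertices. We obtain $\hat p\cdot N\hat p\ge0$, so $\Lambda=+\infty$ for the limit. But $\Lambda$ is a supremum of functions which are continuous under this convergence, so it is lower semicontinuous. This contradicts the upper bound.

Thus the sublevel sets of $\Lambda$ are compact, and a minimizer exists.

**Step 3: the minimizer gives a tower.** Near the minimizer, $\Lambda$ is a smooth function of all the $a_j$ and $b_j$, and it is invariant under the reflection. So all its partial derivatives vanish there. Let $p$ be the maximizer, and put $x=\sum p_qK^X_q$ and $y=\sum p_qK^Y_q$. Since $p$ is a maximizer, the derivatives of $\Lambda$ are those of $p\cdot Mp$ with $p$ held fixed.

Move a finite vertex $q$ at unit speed into its $Y$-edge, and denote derivatives by a dot. At $q$, the function $\dot x$ has coefficients $\frac12p_q$, $-\frac12x_1$ and $\dot x_1-\frac32x_3$ in the degrees $k=-3,-1,1$. For two functions with the same mixed boundary conditions, Green's formula reads
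$$\sum_{q'}\sum_{k>0}k\,(u_{-k}v_k-u_kv_{-k})(q')=0.$$
Applied to $x$ and $\dot x$, it shows that $p\cdot M^Xp$ has derivative $3p_qx_3-\frac12x_1^2$. For $y$ the motion is in the opposite direction, so $p\cdot M^Yp$ has derivative $\frac12y_1^2-3p_qy_3$. Therefore
$$x_1^2-y_1^2-6p_q(x_3-y_3)=0\quad\text{at every finite vertex}.$$

On the other hand, the expansions of $x$ and $y$ at any vertex give
$$4(x_\xi^2+y_\xi^2)=-\frac{p_q(x_1+y_1)}{2\xi^2}\pm\frac{x_1^2-y_1^2-6p_q(x_3-y_3)}{4\xi}+O(1).$$
At the finite vertices, $p_q(x_1+y_1)=p_q(Mp)_q=0$. So $\Phi=4(x_z^2+y_z^2)$ is bounded near every vertex, including $\pm\infty$. It is holomorphic in $S$ and real on the edges, so it is a real constant.

On the edge $(b_1,b_2)$, one of $x,y$ vanishes and the other tends to $+\infty$ at both ends. At a minimum of the latter, $\Phi$ equals minus the square of the normal derivative of the former. So $\Phi<0$ by Hopf's lemma. Multiplying $p$ by a positive constant makes $\Phi=-1$, and we have a tower. ∎
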